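\documentclass[reqno]{amsart}
\usepackage[hidelinks]{hyperref}
\usepackage{amssymb,amsthm,mathtools,bm}
\numberwithin{equation}{section}

\title[Largest Inverse of a Binary Matrix]{On the Largest Inverse and the Possible Determinants of a Binary Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{15A60, 15A15, 15B34, 15B36.}
\keywords{Frobenius norm, anti-Hadamard matrix, determinant spectrum, S-matrix.}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{abstract}
We determine the largest Frobenius norm of the inverse of an $n\times n$ $(0,1)$-matrix up to a constant factor for infinitely many $n$, where it is of order $(n/4)^{n/2}$. For every $n$, we show that it agrees with the maximal determinant up to a quasi-polynomial factor. We also prove that every integer up to a quasi-polynomial fraction of the maximal determinant is the determinant of an $n\times n$ $(0,1)$-matrix.
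\end{abstract}

\maketitle

\section{Introduction}

Call a matrix \emph{binary} if its entries lie in $\{0,1\}$, and a \emph{sign matrix} if they lie in $\{\pm1\}$. We write $\|A\|_F$ for the Frobenius norm, $\|A\|_{\max}$ for the largest modulus of an entry, and $\bm 1$ for the all-ones vector. When a non-singular binary matrix $A$ is used as a weighing design or an optical mask, its quality is measured by $\|A^{-1}\|_F$ or by $|\det A|$. We study the range of these two quantities.

Let $D_n$ be the largest determinant of an $n\times n$ binary matrix, so that $D_{n-1}\le D_n\le nD_{n-1}$. To such a matrix $A$ we attach the sign matrix
\[
\hat A=\begin{bmatrix}1&\bm 1^T\\ \bm 1&\bm 1\bm 1^T-2A\end{bmatrix}.
\]
Every sign matrix of order $n+1$ takes this form after some rows and columns are negated. The Schur complement of the first entry is $-2A$. Hence $|\det\hat A|=2^n|\det A|$, and, for non-singular $A$, the trailing $n\times n$ block of $\hat A^{-1}$ is $-\frac12A^{-1}$. Hadamard's inequality gives $D_n\le 2^{-n}(n+1)^{(n+1)/2}$. Equality holds exactly when there is an S-matrix of order $n$, that is, a binary $A$ for which $\hat A$ is a Hadamard matrix. An equally short argument bounds the inverse.

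\begin{proposition}\label{prop:upper}
If $n\ge2$ and $A$ is an $n\times n$ non-singular binary matrix, then $\|A^{-1}\|_F\le 2e\,(n/4)^{n/2}+2n$.
\end{proposition}

\begin{proof}
Let $\sigma_0\le\dots\le\sigma_n$ be the singular values of $\hat A$. Their squares have sum $(n+1)^2$ and product at least $4^n$. By the inequality of arithmetic and geometric means,
\[
\sigma_0^{-2}\le \frac1{4^{n}}\bigg(\frac{(n+1)^2}{n}\bigg)^{n}\le e^2\Big(\frac n4\Big)^n,\qquad
\sigma_1^{-4}\le(\sigma_0\sigma_1)^{-2}\le \frac1{4^{n}}\bigg(\frac{(n+1)^2}{n-1}\bigg)^{n-1}\le e^3\Big(\frac n4\Big)^n.
\]
The claim follows from $\|A^{-1}\|_F^2\le4\|\hat A^{-1}\|_F^2\le4(\sigma_0^{-2}+n\sigma_1^{-2})$.
\end{proof}

In 1984, Graham and Sloane \cite{GS} asked for the maximum of $\|A^{-1}\|_F$ over binary matrices, and named the maximizers \emph{anti-Hadamard matrices}. The question of which integers occur as $\det A$, known as the determinant spectrum problem, is older \cite{Met}. We show that the elementary upper bounds are nearly attained in both problems.

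\begin{theorem}[Main Result]\label{thm:main}
\leavevmode
\begin{enumerate}
\item Let $n=4(q+1)$, where $q$ is an odd prime power. Then
\[
\frac1{20}\Big(\frac n4\Big)^{n/2}\le\max_A\|A^{-1}\|_{\max}\le\max_A\|A^{-1}\|_F\le6\Big(\frac n4\Big)^{n/2},
\]
where $A$ ranges over the $n\times n$ non-singular binary matrices.
\item There is an absolute constant $C$ such that, for every $n\ge2$ and every integer $d$ with $1\le|d|\le D_ne^{-C\log^3n}$, some $n\times n$ binary matrix $A$ satisfies
\[
\det A=d\qquad\text{and}\qquad\|A^{-1}\|_{\max}\ge |d|^{-1}D_ne^{-C\log^3n}.
\]
\end{enumerate}
\end{theorem}

Part (2) does not require any knowledge of $D_n$. To make it explicit, recall that S-matrices exist in all prime orders $p\equiv3\pmod4$ \cite{Pal}. The prime number theorem for progressions, with its classical error term, supplies such a prime in $[n-o(n/\log n),n]$. Therefore
\begin{equation}\label{eq:Dn}
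D_n=(n/4)^{n/2}e^{o(n)}.
\end{equation}
The denser set of Hadamard orders in \cite[Lemma 2]{You} reduces the $o(n)$ to $O(n^{1/128}\log n)$, though we do not use this.

\begin{corollary}\label{cor}
Among $n\times n$ non-singular binary matrices $A$, each of the following quantities equals $D_ne^{O(\log^3n)}=(n/4)^{n/2}e^{o(n)}$:
\begin{enumerate}
\item the largest max norm, Frobenius norm, spectral norm, or spectral radius of $A^{-1}$;
\item the number of values of $\det A$, and the least positive integer that is not such a value.
\end{enumerate}
Moreover, let $w(n)$ be the least number such that every threshold function of $n$ Boolean variables can be realized with integer weights of modulus at most $w(n)$. Then $w(n)=(n/4)^{n/2}e^{o(n)}$, and the classical bound $w(n)\le2^{-n}(n+1)^{(n+1)/2}$ \cite{Mur} is tight up to a factor $O(\sqrt n)$ when $n=4(q+1)$.
\end{corollary}

The minimum of $\|A^{-1}\|_F$ is the subject of the S-matrix conjecture of Sloane and Harwit \cite{SH}, which states that $\|A^{-1}\|_F\ge\frac{2n}{n+1}$ for all matrices with entries in $[0,1]$. It was proved by Cheng \cite{Che} for odd $n$, by Frankel and Urschel \cite{FU} for $n\ge1000$, and by Zhang \cite{Zha} in general (see also Li \cite{Li}).

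The maximum has been much less well understood. Graham and Sloane \cite{GS} posed all four problems in Corollary \ref{cor}(1), and placed the largest Frobenius norm between a multiple of $2.274^n$ and $2n(n/4)^{n/2}$. Building on H\aa stad's work on threshold gates \cite{Has}, Alon and V\~u \cite{AV} raised the lower bound to $(n/4)^{n/2}2^{-n-o(n)}$, and to $(n/4)^{n/2}2^{-o(n)}$ along powers of two. For determinants, Craigen \cite{Cra} showed that the set of values can have gaps, and Shah \cite{Sha} showed that it contains every integer up to a constant multiple of $2^n/n$. To our knowledge these were the best lower bounds available. In particular, Corollary \ref{cor}(2) answers the question of whether the determinant takes super-exponentially many values (see \cite{Vu}).

We proceed as follows. Section \ref{sec:2} proves Part (1) by an explicit construction, in which a nearly orthogonal sign matrix encodes repeated multiplication by $q$. In Section \ref{sec:3}, we flip random entries of a matrix of maximal determinant. This costs only a polynomial factor in the determinant, and leaves only $O(\log n)$ non-trivial invariant factors (Lemma \ref{lm:few}). In Section \ref{sec:4}, we show that $O(\log^2n)$ additional rows and columns then suffice to produce any smaller determinant (Lemmas \ref{lm:border} and \ref{lm:binary}). We do not determine the best constants in Part (1), nor whether the loss in Part (2) can be made polynomial.

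\section{A proof of Theorem \ref{thm:main} for $n=4(q+1)$}\label{sec:2}

Let $m=q+1$, $n=4m$, and $N=q^{2m}-1$. By Paley's construction \cite{Pal}, there is a conference matrix $Q$ of order $m$. It has zero diagonal, all other entries $\pm1$, and $QQ^T=qI$. We first build a matrix with entries in $\{0,\pm1\}$ whose inverse has an extremely small non-zero entry, and then convert it to a sign matrix. The conversion by $2\times2$ Hadamard blocks is a standard device, used for instance by Miyamoto \cite{Miy}.

\begin{lemma}\label{lm:W}
There is a matrix $W\in\{0,\pm1\}^{n\times n}$ such that
\begin{enumerate}
\item in the partition of $W$ into $2\times2$ blocks, every block has exactly one non-zero entry, and every row and column of $W$ has $m$ non-zero entries,
\item $|\det W|=N$, and some entry of $W^{-1}$ has modulus $1/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take variables $\bm a,\bm b,\bm x,\bm y\in\mathbb R^m$, grouped into the $2m$ pairs $(a_j,y_j)$ and $(x_j,b_j)$. Let $W$ be the coefficient matrix of the following $2m$ pairs of linear forms:
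\begin{align*}
&[Q\bm a]_i+x_{i+1}, &&[Q\bm b]_{i+1}+y_i &&(1\le i<m),\\
&[Q\bm a]_m+y_m, &&[Q\bm b]_1+x_1, &&\\
&[Q^T\bm x]_i+a_i, &&[Q^T\bm y]_i+b_i &&(1\le i\le m).
\end{align*}
In each pair of forms, the two terms involving $Q$ meet every pair of variables once, except for the two pairs missed because of the zero diagonal. The two remaining terms meet exactly those pairs. Each form contains $q+1$ variables and each variable occurs in $q+1$ forms. This proves Property (1).

The forms in the last line have the identity as their coefficient matrix in $(\bm a,\bm b)$. The Schur complement of this block is found by substituting $\bm a=-Q^T\bm x$ and $\bm b=-Q^T\bm y$ into the other forms, which become
\[
x_{i+1}-qx_i,\qquad y_i-qy_{i+1}\qquad(1\le i<m),\qquad y_m-qx_m,\qquad x_1-qy_1.
\]
With $(z_1,\dots,z_{2m})=(x_1,\dots,x_m,y_m,\dots,y_1)$, these are the forms $z_{k+1}-qz_k$, indices taken modulo $2m$. After reordering, the Schur complement is thus $P-qI$, where $P$ is the cyclic shift of order $2m$. We have
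\[
|\det(P-qI)|=N\qquad\text{and}\qquad(P-qI)^{-1}=-\frac1N\sum_{k=0}^{2m-1}q^kP^{2m-1-k}.
\]
The latter is a submatrix of $W^{-1}$, and the term $k=0$ gives Property (2).
\end{proof}

\begin{lemma}\label{lm:explicit}
There is an $n\times n$ binary matrix $A$ with $|\det A|=4$ and $\|A^{-1}\|_{\max}\ge N/2$.
\end{lemma}

\begin{proof}
Let $K=I_{2m}\otimes\left[\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right]$ and $H=KWK$. By Lemma \ref{lm:W}, $H$ is a sign matrix with $|\det H|=2^nN$. Choose $i,j$ with $|[W^{-1}]_{ji}|=1/N$, and put $\bm u=K\bm e_i$ and $\bm v=K\bm e_j$. Each of these vectors has two non-zero entries, equal to $\pm1$. Since $W^{-1}=KH^{-1}K$, we have $|\bm v^TH^{-1}\bm u|=1/N$.

Row $i$ of $W$ has a non-zero entry in a column $c$ outside the block column of $j$. Then $v_c=0$, and $H\bm e_c$ agrees with $\bm u$ or $-\bm u$ on the support of $\bm u$. Negating $\bm u$ if necessary, we may assume that $H\bm e_c+2\bm u$ has entries $\pm1$. In the same way, after possibly negating $\bm v$, there is a row $r$ such that $u_r=0$ and $\bm e_r^TH+2\bm v^T$ has entries $\pm1$. Adding column $c$ to the last column, and then row $r$ to the last row, transforms
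\[
\begin{bmatrix}H&2\bm u\\2\bm v^T&0\end{bmatrix}\qquad\text{into the sign matrix}\qquad
S=\begin{bmatrix}H&H\bm e_c+2\bm u\\ \bm e_r^TH+2\bm v^T&H_{rc}\end{bmatrix}.
\]
Therefore $|\det S|=4|\det H|/N=2^{n+2}$, and the last diagonal entry of $S^{-1}$ has modulus $|\det H/\det S|=N/4$. Negate rows and columns to bring $S$ to the form $\hat A$. Then $|\det A|=4$ and $|[A^{-1}]_{nn}|=N/2$.
\end{proof}

The ratio $N/(n/4)^{n/2}=(1-1/m)^{2m}-m^{-2m}$ increases with $m$, and equals $6560/65536>1/10$ at $m=4$. So Lemma \ref{lm:explicit} gives the lower bound in Theorem \ref{thm:main}(1). Since $n\ge16$, Proposition \ref{prop:upper} gives the upper bound.

\section{Properties of perturbed matrices of maximal determinant}\label{sec:3}

In this section $m$ is any sufficiently large integer. For an integer matrix $M$ and a prime $p$, let $\nu_p(M)$ be the dimension of its kernel over $\mathbb F_p$. If $M$ is square and non-singular, then $\max_p\nu_p(M)$ is the number of invariant factors larger than one in its Smith normal form. This number can be of order $m$ for an S-matrix, and our goal is to reduce it to $O(\log m)$.

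Let $M_0$ be an $m\times m$ binary matrix with $\det M_0=D_m$. Obtain $M_{k+1}$ from $M_k$ by flipping one entry, chosen uniformly and independently of earlier choices. We set
\[
a=2400,\qquad \tau=\lceil am\log m\rceil,\qquad g=a\big(\lceil\log_2m\rceil+1\big).
\]
We also fix a prime $p_0>m!$. Every submatrix of an $m\times m$ binary matrix has the same rank over $\mathbb F_{p_0}$ as over $\mathbb Q$.

\begin{lemma}\label{lm:mean}
For every $k\ge0$, $\ \mathbb E\det M_k\ge(1-2/m)^kD_m$.
\end{lemma}

\begin{proof}
For a binary $M$, put $S=2M-\bm 1\bm 1^T$. Then $\det M=f_1(S)+f_2(S)$, where
\[
f_1(S)=2^{-m}\det S\qquad\text{and}\qquad f_2(S)=2^{-m}\,\bm 1^T\mathrm{adj}(S)\bm 1
\]
are multilinear in the entries and homogeneous of degrees $m$ and $m-1$. Replacing $S$ by $-S$ shows that $|\det(\bm 1\bm 1^T-M)|=|f_1-f_2|$. At $M=M_0$, maximality gives $|f_1-f_2|\le f_1+f_2$, so $f_1,f_2\ge0$ there. Finally, each flip multiplies the expectation of a multilinear monomial of degree $h\le m$ by $1-2h/m^2\ge1-2/m$.
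\end{proof}

Next we show that a large kernel modulo any prime must involve most coordinates. We use a Fourier estimate in the style of Hal\'asz \cite{Hal}. To treat all primes at once we follow an idea used by Nguyen and Wood \cite{NW}, and track only the primes dividing non-zero minors that have already been revealed.

Given a subspace $V\subseteq\mathbb F_p^J$, call $I\subseteq J$ \emph{free} if the restriction map $V\to\mathbb F_p^I$ is onto.

\begin{lemma}\label{lm:fourier}
Let $0<\delta\le\frac12$, and let $\bm x\in\{0,1\}^J$ have independent entries, each equal to $1$ with probability $\delta$ or $1-\delta$. If $V\subseteq\mathbb F_p^J$ has $L\ge1$ disjoint free sets of size $a$, then
\[
\mathbb P(\bm x\perp V)\le\exp\Big(-\frac a4\min\{\delta L,1\}\Big).
\]
\end{lemma}

\begin{proof}
For $z\in\mathbb F_p$, let $\phi(z)=|1-\delta+\delta e^{2\pi\mathrm iz/p}|\le1$. Let $\bm w$ be uniform in $V$ and $z$ uniform in $\mathbb F_p$. The coordinates of $\bm w$ in a free set are independent and uniform. Orthogonality of characters, followed by H\"older's inequality over the $L$ free sets, gives
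\[
\mathbb P(\bm x\perp V)=\mathbb E\,e^{2\pi\mathrm i\langle\bm w,\bm x\rangle/p}\le\mathbb E\prod_{j\in J}\phi(w_j)\le\big(\mathbb E\,\phi(z)^L\big)^a.
\]
Put $\xi=\sin^2(\pi z/p)\in[0,1]$, so that $\mathbb E\xi=\frac12$ and $\phi(z)^2=1-4\delta(1-\delta)\xi\le e^{-2\delta\xi}$. By convexity,
\[
\mathbb E\,\phi(z)^L\le\mathbb E\,e^{-\delta L\xi}\le\tfrac12\big(1+e^{-\delta L}\big)\le1-\tfrac14\min\{\delta L,1\}.\qedhere
\]
\end{proof}

The \emph{support} of a subspace is the set of coordinates on which it does not vanish identically. Call an $m\times m$ binary matrix $M$ \emph{spread} if, for every prime $p$ with $\nu_p(M)\ge g$, its left and right kernels over $\mathbb F_p$ both have support of size greater than $0.9m$.

\begin{lemma}\label{lm:spread}
For $\tau\le k\le2\tau$, the matrix $M_k$ is spread with probability at least $1-m^{-8a}$.
\end{lemma}

\begin{proof}
Let $M=M_\kappa$, where $\kappa$ is an independent Poisson variable with mean $k$. The entries of $M$ are independent, and each differs from its value in $M_0$ with probability
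\[
\delta=\frac{1-e^{-2k/m^2}}2\ge\frac{a\log m}{2m}.
\]
Suppose that, for some prime $p$, the right kernel of $M$ over $\mathbb F_p$ has dimension at least $g$ and support of size at most $0.9m$. For a set $J$ of columns, let $V_J\subseteq\mathbb F_p^J$ be the kernel of the submatrix formed by these columns.

We claim that there is a set $J$ of size $t\in[a,0.9m]$ such that $V_J$ has at least $t/(2a)$ disjoint free sets of size $a$. Start with the support of the kernel as $J$. Let $J'$ be the union of a maximal collection of disjoint free sets of size $a$, and stop if $|J'|\ge|J|/2$. By maximality, the restriction of $V_J$ to $J\setminus J'$ has dimension less than $a$, so $\dim V_{J'}\ge\dim V_J-a$. If we did not stop, replace $J$ by $J'$ and repeat. After $i\le\lceil\log_2m\rceil$ replacements,
\[
a\le g-ia\le\dim V_J\le|J|<2^{-i}m.
\]
This is impossible for $i=\lceil\log_2m\rceil$, so the procedure stops earlier, proving the claim.

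Consider the rows of $M$ restricted to $J$. Rows that form a basis of their span over $\mathbb F_p$ are also independent over $\mathbb Q$. So there is a set $R$ of exactly $t$ rows that spans over both fields. Let $B$ be the $t\times t$ submatrix indexed by $R$ and $J$. Then $V_J$ is the kernel of $B$ over $\mathbb F_p$, and every row outside $R$ is orthogonal to it. Also, $I$ is free exactly when deleting the columns $I$ from $B$ does not lower the rank.

If $p$ divides no non-zero minor of $B$, then all submatrices of $B$ have the same rank over $\mathbb F_p$ and $\mathbb F_{p_0}$. In that case the kernel of $B$ over $\mathbb F_{p_0}$ has the same free sets, and it too is orthogonal to every row, because $R$ spans over $\mathbb Q$. We may therefore assume that $p=p_0$ or that $p$ divides a non-zero minor of $B$. There are at most $4^t$ minors, each of modulus at most $t!\le2^{t^2}$. Given $B$, this leaves at most $4^tt^2+1\le e^{4t}$ primes.

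Now fix $J$ and $R$, condition on $B$, and fix one of these primes for which the kernel of $B$ has the required free sets. The $m-t\ge m/10$ rows outside $R$ are independent. By Lemma \ref{lm:fourier}, they are all orthogonal to this kernel with probability at most
\[
\exp\Big(-\frac m{10}\min\Big\{\frac{\delta t}8,\frac a4\Big\}\Big)\le e^{-a\theta_t/160}=e^{-15\theta_t},\qquad\text{where }\theta_t=\min\{t\log m,m\}.
\]
We have $\binom mt^2e^{4t}\le e^{6\theta_t}$, and $\theta_t\ge a\log m$ for $t\ge a$. Summing over $t$, and treating the left kernel in the same way, we find that $M$ fails to be spread with probability at most $2m^{1-9a}$. Since $\mathbb P(\kappa=k)\ge1/(e\sqrt k)\ge1/m$, the matrix $M_k$ fails to be spread with probability at most $2m^{2-9a}\le m^{-8a}$.
\end{proof}

\begin{lemma}\label{lm:few}
For all sufficiently large $m$, there is an $m\times m$ binary matrix $M$ with
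\[
\det M\ge m^{-6a}D_m\qquad\text{and}\qquad\max_p\nu_p(M)\le g+(6a+4)\log_2m.
\]
\end{lemma}

\begin{proof}
A flip changes $\nu_p$ by at most one. Suppose that $i$ is in the support of the left kernel and $j$ is in the support of the right kernel. Then $\bm e_i$ is outside the column space and $\bm e_j$ is outside the row space, so flipping entry $(i,j)$ lowers $\nu_p$ by one. If the matrix is spread and $\nu_p\ge g$, this happens with probability at least $0.81$. Because $0.81/2+0.19\cdot2<0.8$, for spread $M_k$ and every $p$ we have
\[
\mathbb E\big[2^{\nu_p(M_{k+1})}\bigm|M_0,\dots,M_k\big]\le0.8\cdot2^{\nu_p(M_k)}+2^g.
\]
For $k\ge\tau$, let $Z_{p,k}=2^{\nu_p(M_k)}$ if $M_\tau,\dots,M_{k-1}$ are all spread, and $Z_{p,k}=0$ otherwise. Iterating the last inequality gives
\begin{equation}\label{eq:drift}
\mathbb E\big[Z_{p,l}\bigm|M_0,\dots,M_k\big]\le0.8^{\,l-k}Z_{p,k}+5\cdot2^g\qquad\text{for }\tau\le k\le l.
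\end{equation}

Let $\mathcal P_k$ be the set of primes with $\nu_p(M_k)\ne\nu_{p_0}(M_k)$. All of them divide any non-zero minor of $M_k$ of the largest possible order, so $|\mathcal P_k|\le m^2$. A prime in $\mathcal P_{2\tau}$ either lies in $\mathcal P_\tau$ or enters the set at a later step. Hence
\[
\max_pZ_{p,2\tau}\le\sum_{p\in\mathcal P_\tau\cup\{p_0\}}Z_{p,2\tau}+\sum_{k=\tau}^{2\tau-1}\ \sum_{p\in\mathcal P_{k+1}\setminus\mathcal P_k}Z_{p,2\tau}.
\]
Note that $Z_{p,\tau}\le2^m$ and $0.8^{\tau-1}2^m\le1$. By \eqref{eq:drift}, the first sum has expectation at most $(m^2+1)(1+5\cdot2^g)$. For $p\notin\mathcal P_k$ we have $Z_{p,k+1}\le2Z_{p_0,k}$. Apply \eqref{eq:drift} to $p$ from time $k+1$, and then to $p_0$ from time $\tau$. This bounds the expectation of the $k$th inner sum by
\[
m^2\big(2\cdot0.8^{2\tau-k-1}\,\mathbb EZ_{p_0,k}+5\cdot2^g\big)\le m^2(2+15\cdot2^g).
\]
Altogether $\mathbb E\max_pZ_{p,2\tau}\le m^42^g$. By Markov's inequality and Lemma \ref{lm:spread}, the matrix $M_{2\tau}$ violates the stated bound on $\max_p\nu_p$ with probability at most
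\[
m^{-6a}+\tau m^{-8a}\le2m^{-6a}.
\]
Such outcomes contribute at most $2m^{-6a}D_m$ to $\mathbb E\det M_{2\tau}$. By Lemma \ref{lm:mean}, this expectation is at least $m^{-5a}D_m$. So some other outcome has determinant at least $(m^{-5a}-2m^{-6a})D_m\ge m^{-6a}D_m$.
\end{proof}

\section{A proof of Theorem \ref{thm:main} for arbitrary $n$}\label{sec:4}

We now border the matrix of Lemma \ref{lm:few}. The first lemma prescribes the determinant using a few rows and columns with polynomially bounded entries. The second removes the non-binary entries, in the spirit of Valiant's reduction for the permanent \cite{Val}.

\begin{lemma}\label{lm:border}
Let $1\le s\le m$, and let $M$ be an $m\times m$ binary matrix with $|\det M|=D>0$ and $\max_p\nu_p(M)\le s$. For every integer $1\le d\le D$, there is an integer matrix
\[
B=\begin{bmatrix}M&X\\Y^T&Z\end{bmatrix}
\]
of order $m+s$ with $\|B\|_{\max}\le m^2+1$, $|\det B|=d$, and $\|B^{-1}\|_{\max}\ge D/d$.
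\end{lemma}

\begin{proof}
By the Smith normal form, $M=U(I_{m-s}\oplus\Delta)V$, where $U$ and $V$ are unimodular and $\Delta=\mathrm{diag}(d_1,\dots,d_s)$ has positive integer entries with product $D$. Put $\omega_j=d_{j+1}\cdots d_s$, with $\omega_s=1$. Expand $d$ greedily as $d=\sum_jt_j\omega_j$, with integers $0\le t_j\le d_j$, and let
\[
T=\begin{bmatrix}1&-d_2&&\\&\ddots&\ddots&\\&&1&-d_s\\t_1&\cdots&t_{s-1}&t_s\end{bmatrix}.
\]
Then $T\bm\omega=d\,\bm e_s$. Replacing the last column of $T$ by $T\bm\omega$ does not change the determinant, so $\det T=d$. Moreover, $\|T\Delta^{-1}\|_{\max}\le1$, and the $(1,s)$ entry of $(T\Delta^{-1})^{-1}=\Delta T^{-1}$ is $d_1\omega_1/d=D/d$. It therefore suffices to find integer matrices $X,Y,Z$ of the required size with Schur complement
\[
Z-Y^TM^{-1}X=T\Delta^{-1}.
\]

Let $E$ consist of the last $s$ columns of $I_m$, and put $X_0=UE$ and $Y_0^T=-TE^TV$. Then $Y_0^TM^{-1}X_0=-T\Delta^{-1}$. Let $\Theta$ and $\Phi$ be the entrywise fractional parts of $M^{-1}X_0$ and $M^{-T}Y_0$, and set $X=M\Theta$ and $Y=M^T\Phi$. Thus $X=X_0-MF$ and $Y=Y_0-M^TG$ for some integer matrices $F$ and $G$. It follows that $X$ and $Y$ are integer matrices with entries in $[0,m]$, and that $Y^TM^{-1}X-Y_0^TM^{-1}X_0$ is an integer matrix. We take this last matrix as $Z$. Since
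\[
Z=Y^TM^{-1}X+T\Delta^{-1}=\Phi^TM\Theta+T\Delta^{-1},
\]
we have $\|Z\|_{\max}\le m^2+1$.
\end{proof}

\begin{lemma}\label{lm:binary}
Let $B$ be a non-singular integer matrix of order $h$ with $\|B\|_{\max}<2^\ell$, all of whose non-binary entries lie in the union of $s$ rows and $s$ columns. Then there is a binary matrix $A$ of order $h+6s\ell$ such that $\det A=\det B$ and $B^{-1}$ is the leading block of $A^{-1}$.
\end{lemma}

\begin{proof}
View the rows of $B$ as linear forms in $x_1,\dots,x_h$, and fix a column $j$. Put $u_0=x_j$. For $i=0,\dots,\ell-1$, in order, append the variables $v_i,w_i,u_{i+1}$ and the forms
\[
u_i+v_i,\qquad u_i+w_i,\qquad v_i+w_i+u_{i+1}.
\]
The coefficient matrix of the new forms in the new variables is unit lower triangular. These forms vanish exactly when $u_i=2^ix_j$ and $v_i=w_i=-2^ix_j$ for all $i$. In the $r$th original form, use the binary expansion of $|B_{rj}|$ to replace the term $B_{rj}x_j$ by a sum of distinct $u_i$ if $B_{rj}\ge0$, or of distinct $v_i$ if $B_{rj}<0$.

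In the resulting matrix, the Schur complement of the new triangular block is $B$. So the determinant is unchanged, and $B^{-1}$ is the leading block of the inverse. Column $j$ and the $3\ell$ new rows and columns are binary, and no other entry has changed. Apply this step to each of the $s$ columns, and then apply the transposed step to each of the $s$ rows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
We may assume that $n$ is large, since enlarging $C$ makes the statement vacuous for bounded $n$. Let $m=n-\lceil C_1\log^2n\rceil$, where $C_1$ is an absolute constant, and take $M$ from Lemma \ref{lm:few}. Then
\[
\det M\ge m^{-6a}D_m\ge n^{-6a-(n-m)}D_n\ge D_ne^{-C\log^3n}
\]
for a suitable $C$. Apply Lemma \ref{lm:border} to $|d|$ with $s=\lceil g+(6a+4)\log_2m\rceil$, and then Lemma \ref{lm:binary} with $\ell=\lceil3\log_2m\rceil$. We obtain a binary matrix with determinant $\pm d$ whose inverse has an entry of modulus at least $(\det M)/|d|$. Its order is $m+s+6s\ell$. Since $s+6s\ell=O(\log^2n)$ with a constant independent of $C_1$, this order is at most $n$ when $C_1$ is large enough. Take the direct sum with an identity matrix to reach order $n$, and exchange two rows if the determinant has the wrong sign.
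\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Cramer's rule, $\|A^{-1}\|_{\max}\le D_n$. So all quantities in (1) are at most $nD_n$, and those in (2) are at most $2D_n$. Theorem \ref{thm:main}(2) gives the matching lower bounds directly, except for the spectral radius.

For the latter, take a binary $A$ of order $n-1$ whose inverse has an entry $\beta$ with $|\beta|\ge D_ne^{-O(\log^3n)}$. The inverse of $A\oplus[1]$ contains the submatrix $\mathrm{diag}(\beta,1)$. Permute its columns so that these two entries are on the diagonal. Exchanging their two columns changes the trace by $-(\beta+1)$. One of these two matrices therefore has an eigenvalue of modulus at least $(|\beta|-1)/(2n)$, and each is the inverse of a binary matrix.

For threshold functions we follow Alon and V\~u \cite{AV}. Given a non-singular binary $A$ of order $n$, index the rows and columns of $\hat A$ from $0$. Choose a row $l\ge1$ of $\hat A^{-1}$ with an entry of modulus $\frac12\|A^{-1}\|_{\max}$. Let $\bm\varepsilon\in\{\pm1\}^{n+1}$ agree in sign with this row, put $\bm w=\hat A^{-1}\bm\varepsilon$, and consider the indicator of $w_0+\sum_iw_ix_i>0$ on $\{\pm1\}^n$. In any realization with integer weights $w_1',\dots,w_n'$, we may choose the constant term $w_0'$ in $\frac12+\mathbb Z$. The entries of $\hat A\bm w'$ then have signs $\bm\varepsilon$ and modulus at least $\frac12$, so
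\[
w_l'=\sum_i[\hat A^{-1}]_{li}\,[\hat A\bm w']_i\ge\tfrac14\|A^{-1}\|_{\max}.
\]
Both claims about $w(n)$ now follow from Theorem \ref{thm:main}, \eqref{eq:Dn}, and the upper bound from \cite{Mur}.
\end{proof}

\end{document}
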